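# The secondary term in the sharp count of quartic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the number of $S_4$-quartic fields of absolute discriminant at most $X$, subject to any finite set of local conditions, is $c_1X+c_2X^{5/6}+O(X^{5/6-\delta_0})$ for an absolute constant $\delta_0>0$. The secondary term was previously known only for smoothed counts.

## 1. Introduction

Let $\mathcal P$ be a finite set of places of $\mathbb Q$. For $v\in\mathcal P$, let $\Sigma_v$ be a set of étale quartic $\mathbb Q_v$-algebras. Let $\mathcal F(\Sigma)$ be the set of $S_4$-quartic fields $K$, up to isomorphism, with $K\otimes\mathbb Q_v\in\Sigma_v$ for all $v\in\mathcal P$. Let $N_\Sigma(X)$ count those with $|\operatorname{Disc}K|\le X$.

**Previous results.** Bhargava [B2] found the asymptotic number of $S_4$-quartic fields. Belabas, Bhargava and Pomerance [BBP] obtained the error term $O(X^{23/24+\epsilon})$, the best published one I know of. For cubic fields, a secondary term of order $X^{5/6}$ was established in [BST] and [TT], and the error term was reduced to $O(X^{2/3+\epsilon})$ in [BTT]. For quartic fields, Shankar and Tsimerman recently treated smoothed counts.

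**Theorem A** ([ST2, Theorem 1], extending [ST1]). *There are explicit constants $C_1(\Sigma)$ and $C_{5/6}(\Sigma)$ such that for every $\psi\in C_c^\infty(0,\infty)$, with Mellin transform $\tilde\psi$,*
$$\sum_{K\in\mathcal F(\Sigma)}\psi\Big(\frac{|\operatorname{Disc}K|}X\Big)=C_1(\Sigma)\tilde\psi(1)X+C_{5/6}(\Sigma)\tilde\psi(5/6)X^{5/6}+O_{\psi,\Sigma,\epsilon}(X^{13/16+\epsilon}).$$

They leave the sharp count open and explain the obstacle [ST1, §1]. The zeta function counting lattice points in a 12-dimensional ball has a similar functional equation, and there the error cannot be $o(X^{5/6})$. So the functional equation alone does not suffice. We settle the problem.

**Theorem 1.** *There is an absolute constant $\delta_0>0$ such that for every $\Sigma$,*
$$N_\Sigma(X)=C_1(\Sigma)X+\tfrac65C_{5/6}(\Sigma)X^{5/6}+O_\Sigma(X^{5/6-\delta_0}).$$

Together with the known counts for the other Galois groups ([CDO], [BS+]), this gives a formula of the same shape for all quartic fields. We do not compute $\delta_0$.

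**Method.** We follow the strategy of Bhargava, Taniguchi and Thorne [BTT]: sieve for maximality with a discriminant-reducing identity, smooth each dyadic block of sieve moduli at a scale adapted to its density, and bound the dual sums on average over the modulus. There are two new ingredients.

* An exact discriminant-reducing identity for quartic rings, all of whose weights are defined modulo $p$ (§3). The switching technique comes from [BST], and index-$p$ switching was used in [ST1].
* Cancellation in the dual sums. Every nonzero contraction of the third derivative of $|\operatorname{Disc}|^{1/12}$ has rank at least $5$ (§4). For the ball this rank can be $2$. Rank $5$ is just enough for van der Corput's method in twelve variables to pass the exponent $5/6$. Van der Corput's method was applied to convex bodies in [M], and to the cubic Shintani zeta function in [HL].

Throughout, $e(x)=e^{2\pi ix}$, and implied constants may depend on $\Sigma$ and $\epsilon$. *Negligible* means $O_N(X^{-N})$ for all $N$. We may assume that $2,3,\infty\in\mathcal P$ and that $\Sigma_\infty$ is a single signature.

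## 2. Pairs of ternary quadratic forms

Let $V$ be the space of pairs $x=(A,B)$, where $A=\sum_{i\le j}a_{ij}U_iU_j$ and $B=\sum_{i\le j}b_{ij}U_iU_j$. For $t\in\mathbb P^1$, write $x_t$ for the corresponding member of the pencil. The group $G=\mathrm{GL}_2\times\mathrm{GL}_3$ acts on $V$.

Let $\Delta(x)$ be the discriminant of the binary cubic $4\det(t_1A+t_2B)$. It has bidegree $(6,6)$, and $\Delta(gx)=(\det g_2)^6(\det g_3)^8\Delta(x)$. Put
$$F=|\Delta|^{1/12},\qquad V^\circ=\{\Delta\ne0\},\qquad\Gamma=G(\mathbb Z),\qquad\sum{}'f(x)=\sum_{x\in\Gamma\backslash(V(\mathbb Z)\cap V^\circ)}\frac{f(x)}{|\Gamma_x|}.$$
The set $V^\circ(\mathbb C)$ is one orbit. The set $V^\circ(\mathbb R)$ has three orbits, one for each signature.

We use the following facts from [B1] and [W]. Each $x\in V(\mathbb Z)\cap V^\circ$ defines a quartic ring of discriminant $\Delta(x)$, whose étale algebra depends only on the $G(\mathbb Q)$-orbit. The maximal order of an étale quartic algebra $K$ comes from exactly one $\Gamma$-orbit, and there $|\Gamma_x|=2|\operatorname{Aut}K|$. The parametrization holds compatibly over $\mathbb Z_p$. If the base locus $\mathrm{Bs}(x)=\{A=B=0\}\subset\mathbb P^2_{\mathbb F_p}$ is finite, then the ring over $\mathbb Z_p$ is the coordinate ring of $\{A=B=0\}\subset\mathbb P^2_{\mathbb Z_p}$.

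We identify $V$ with its dual by $\langle x,x'\rangle=\operatorname{tr}AA'+\operatorname{tr}BB'$, using Gram matrices. The dual lattice of $V(\mathbb Z)$ lies between $2V(\mathbb Z)$ and $V(\mathbb Z)$. Since $V$ is a regular prehomogeneous space, $\iota=\nabla\log F$ is a diffeomorphism of $V^\circ(\mathbb R)$, and $c_0F(\iota x)F(x)=1$ for a constant $c_0>0$ (see [SS]).

### Reduction theory

We use Bhargava's averaging method [B2]. Let $G^1\subset G(\mathbb R)$ be the subgroup where both determinants are $\pm1$. For $\Gamma$-invariant $\Phi$ and $f\in C_c(V^\circ(\mathbb R))$, unfolding gives
$$\int_{G^1/\Gamma}\sum_{x\in V(\mathbb Z)}\Phi(x)f(gx)\,dg=\sum{}'\Phi(x)\int_{G^1}f(gx)\,dg.\tag{1}$$
Fix a smooth $\omega\ge0$ on $V^\circ(\mathbb R)$, invariant under positive scalars and compactly supported on $\{F=1\}$, with $\int_{G^1}\omega(gx)\,dg=1$ for all $x$.

Let $\alpha,\beta,\gamma\ge0$. Let $a\in G^1$ be the diagonal element multiplying the coordinate $i$ by $w_i$, where:

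| $i$ | $a_{11}$ | $a_{12}$ | $a_{13}$ | $a_{22}$ | $a_{23}$ | $a_{33}$ |
|---|---|---|---|---|---|---|
| $\alpha+\log w_i$ | $-4\beta-2\gamma$ | $-\beta-2\gamma$ | $-\beta+\gamma$ | $2\beta-2\gamma$ | $2\beta+\gamma$ | $2\beta+4\gamma$ |

and $w(b_{ij})=e^{2\alpha}w(a_{ij})$. Thus $\prod w_i=1$. Put $\mu=e^{-2\alpha-6\beta-6\gamma}$. By the theory of Siegel sets, there is a compact $\mathcal K\subset G^1$ such that the elements $g=ka^{-1}$ with $k\in\mathcal K$ contain a fundamental domain for $G^1/\Gamma$. For $f\ge0$ on this domain,
$$\int f\,dg\ll\iiint\sup_kf(ka^{-1})\,\mu\,d\alpha\,d\beta\,d\gamma.\tag{2}$$

**Lemma 2.** *Let $\Omega\subset V^\circ(\mathbb R)$ be compact, let $\Lambda=e^\lambda\ge2$, and suppose that $\Lambda a\Omega$ contains an integral point. Let $I=\{i:\Lambda w_i<c_\Omega\}$, where $c_\Omega$ is so small that the coordinates in $I$ vanish at all such points. Then $\alpha+\beta+\gamma\ll\lambda$, the set $I$ appears in the table below, and*
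$$\mu\prod_i(1+\Lambda w_i)\ll\Lambda^{12}e^{E_I}\ll\Lambda^{12}.$$

| row | $I$ | $E_I$ |
|---|---|---|
| 1 | $\emptyset$ | $-2\alpha-6\beta-6\gamma$ |
| 2 | $a_{11}$ | $-\alpha-2\beta-4\gamma-\lambda$ |
| 3 | $a_{11},a_{12}$ | $-\beta-2\gamma-2\lambda$ |
| 4 | $a_{11},b_{11}$ | $-2\alpha+2\beta-2\gamma-2\lambda$ |
| 5 | $a_{11},a_{12},b_{11}$ | $-\alpha+3\beta-3\lambda$ |
| 6 | $a_{11},a_{12},a_{13}$ | $\alpha-3\gamma-3\lambda$ |
| 7 | $a_{11},a_{12},a_{22}$ | $\alpha-3\beta-3\lambda$ |
| 8 | $a_{11},a_{12},a_{13},a_{22}$ | $2\alpha-2\beta-\gamma-4\lambda$ |
| 9 | $a_{11},a_{12},a_{22},b_{11}$ | $\beta+2\gamma-4\lambda$ |

*Proof.* The discriminant vanishes in each of the cases
$$A\in\mathbb R U_3^2;\qquad a_{11}=a_{12}=b_{11}=b_{12}=0;\qquad a_{11}=a_{12}=a_{13}=b_{11}=0,\tag{3}$$
because the conics do not meet transversally. So $I$ omits $a_{23}$, $b_{12}$, and one of $a_{13},b_{11}$. The ordering of the $w_i$ now gives the list, with $E_I=\log\mu-\sum_{i\in I}\log(\Lambda w_i)$.

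Up to $O(1)$, we have $\alpha-2\beta-\gamma\le\lambda$ and $-\alpha+\beta+2\gamma\le\lambda$, and either $\alpha+\beta-\gamma\le\lambda$ or $-\alpha+4\beta+2\gamma\le\lambda$. Hence $2\beta+\gamma\le2\lambda$ and $\alpha\le3\lambda$. These inequalities give $E_I\le O(1)$. ∎

By (1) and (2), it follows that $\sum'|\Delta(x)|^{-s}$ converges for $s>1$.

### Switching

Let $h\in G(\mathbb Q)$ be diagonal with $p$-power entries, and put $\Gamma_h=\Gamma\cap h^{-1}\Gamma h$. Let $f$ be $\Gamma_h$-invariant and supported on $V(\mathbb Z)\cap h^{-1}V(\mathbb Z)$. Let $\Psi$ be a product of a function of the signature and of $G(\mathbb Z_{p'})$-invariant functions at primes $p'\ne p$. Then, for any function $k$ for which the sums converge absolutely,
$$\sum{}'\Psi(x)k(|\Delta(x)|)\sum_{\sigma\in\Gamma_h\backslash\Gamma}f(\sigma x)=\sum{}'\Psi(y)k(|\Delta(h^{-1}y)|)\sum_{\sigma\in\Gamma_{h^{-1}}\backslash\Gamma}f(h^{-1}\sigma y).\tag{4}$$
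Indeed, the two sides are stabilizer-weighted sums over $\Gamma_h$-orbits and over $\Gamma_{h^{-1}}$-orbits. Since $\Gamma_{h^{-1}}=h\Gamma_hh^{-1}$, the substitution $y=hx$ matches them.

## 3. A discriminant-reducing identity

Let $p\ge5$. Points $v$, lines $\mathfrak l$ and members $t$ are taken over $\mathbb F_p$. Put $z(x)=\#\mathrm{Bs}(x)(\mathbb F_p)$. Write $\mathfrak l\subset x_t$ if $x_t$ vanishes identically on $\mathfrak l$.

Consider the members of rank two whose vertex is not in $\mathrm{Bs}(x)$. Let $\varpi(x)$ be the number of these that are split minus the number that are nonsplit. Such members are simple roots of the binary cubic, so $|\varpi|\le3$. Define $G(\mathbb F_p)$-invariant functions on $V(\mathbb F_p)$ by
$$\begin{aligned}
\phi_{2,p}&=-\#\{(t,\mathfrak l):\mathfrak l\subset x_t\},\\
\phi_{4,p}&=\varpi+\#\{(v,t,\mathfrak l):v\in\mathrm{Bs}(x),\ v\in\mathfrak l\subset x_t\}-z,\\
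\phi_{6,p}&=(z-1)\,\#\{t:x_t\text{ is nonsingular}\},\\
\phi_{8,p}&=p\,(p^2+p+1-(p+1)z),\\
\phi_{12,p}&=-p^3.
\end{aligned}$$

Let $\mathbf q=(q_2,q_4,q_6,q_8,q_{12})$ run over tuples of pairwise coprime squarefree positive integers prime to $\mathcal P$. Let $\Phi_\Sigma$ be the indicator function of those $x$ that are maximal, with algebra in $\Sigma_p$, at every prime $p\in\mathcal P$. At each such prime this set is a finite union of compact open orbits, so $\Phi_\Sigma$ has a period $M$ supported on $\mathcal P$. Put
$$\Phi_{\mathbf q}=\Phi_\Sigma\prod_j\prod_{p\mid q_j}\phi_{j,p},\qquad P_{\mathbf q}=\prod_jq_j^{\,j}.$$
Let $\sum''$ denote $\sum'$ restricted to the signature $\Sigma_\infty$.

**Proposition 3.** *Let $k$ have compact support, and let $K$ run over all étale quartic algebras satisfying $\Sigma$. Then*
$$\sum_K\frac{k(|\operatorname{Disc}K|)}{2|\operatorname{Aut}K|}=\sum_{\mathbf q}\sum{}''\Phi_{\mathbf q}(x)\,k(P_{\mathbf q}|\Delta(x)|).$$

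*Proof.* Fix $p\notin\mathcal P$ and a nondegenerate $x\in V(\mathbb Z_p)$. For a rational point $v\in\mathrm{Bs}(x)$, let $\mathfrak m_v$ be its maximal ideal on $\mathbb P^2_{\mathbb Z_p}$. Let $n(v)$ be the number of $t$ with $x_t\in\mathfrak m_v^2$. For $v=(1:0:0)$, the condition $A\in\mathfrak m_v^2$ means $p^2\mid a_{11}$ and $p\mid a_{12},a_{13}$.

We have $n(v)=n'(v)+p\,d(v)$. Here $n'(v)\in\{0,1\}$ indicates that $A,B$ are dependent in $\mathfrak m_v/\mathfrak m_v^2$, and $d(v)\in\{0,1\}$ indicates that both lie in $\mathfrak m_v^2$.

If $\mathrm{Bs}(x)$ is finite, then $x$ is maximal exactly when the scheme $A=B=0$ over $\mathbb Z_p$ is regular, and $n'$ detects its nonregular rational points. A nonregular point is nonreduced modulo $p$, so there are at most two geometrically. Put $\Pi=1$ if there are two rational ones, and $\Pi=-1$ if there are two conjugate ones. In all other cases, including infinite $\mathrm{Bs}(x)$, put $\Pi=0$.

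Let $N$ be the number of lines in $\mathrm{Bs}(x)$, and $N(v)$ the number of these through $v$. Let $\chi$ indicate that $A,B$ modulo $p$ span the multiples of a single nonsingular form. We claim that
$$\begin{aligned}1_{\max}=1&-\sum_vn(v)+\Pi+\sum_{\mathfrak l\subset\mathrm{Bs}(x)}\Big(\sum_{v\in\mathfrak l}n(v)-1\Big)\\&+\chi\Big(\sum_vn'(v)-1\Big)+p\sum_vd(v)(1-N(v))-p^3\,1_{p\mid x}.\end{aligned}\tag{5}$$
Without the terms involving $\Pi$, $\chi$ and $p^3$, the right side equals
$$\Xi=1-N-\sum_vn'(v)(1-N(v)).$$
If $\mathrm{Bs}(x)$ is finite, (5) is therefore inclusion–exclusion.

Otherwise the conics share a line or some member vanishes. Then $x$ is nonmaximal, by the third or fourth substitution in the table below. The right side of (5) vanishes in each case:

* $A,B$ are independent modulo $p$ and share a line. A base point off the line is transversal, so $\Xi=0$.
* They span one singular conic. Then $n'=1$ at its singular points. For a split pair, a nonsplit pair and a double line, $\Xi$ is respectively $1-2+1$, $1-0-1$ and $1-1-0$.
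* They span one nonsingular conic. Then the term with $\chi$ cancels $\Xi$.
* $p\mid x$. Then $\Xi=1+(p-1)(p^2+p+1)=p^3$.

This proves (5).

Next suppose $\Pi\ne0$. Take the line through the two points to be $U_3=0$. After a change of basis, $A$ vanishes on it modulo $p$, and $B$ has simple zeros at the two points. Both points are nonreduced, so $A\equiv a_{33}U_3^2\not\equiv0$. Both are nonregular exactly when $p^{-1}A|_{U_3=0}$ is a multiple of $B|_{U_3=0}$ modulo $p$. Hence for a unique member $A$, indexed by $\mathbb P^1(\mathbb Z/p^2)$, we have
$$p^2\mid a_{11},a_{12},a_{22},\qquad p\mid a_{13},a_{23},\qquad p\nmid a_{33},$$
and $\Pi$ is the Legendre symbol of $b_{12}^2-4b_{11}b_{22}$. Conversely, these conditions with a nonzero symbol imply $\Pi\ne0$.

Now apply (4) to the six nonconstant terms of (5), in order.

| term | $y=hx$ | $\Delta(x)/\Delta(y)$ | new weight |
|---|---|---|---|
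| $-\sum n(v)$ | $(A,pB)(U_1/p,U_2,U_3)$ | $p^2$ | $\phi_{2,p}$ |
| $\Pi$ | $(A/p^2,B)(U_1,U_2,pU_3)$ | $p^4$ | $\varpi$ |
| common lines | $p^{-1}(A,B)(U_1,U_2,pU_3)$ | $p^4$ | $\phi_{4,p}-\varpi$ |
| term with $\chi$ | $(A/p,B)$ | $p^6$ | $\phi_{6,p}$ |
| term with $d(v)$ | $(A,B)(U_1/p,U_2,U_3)$ | $p^8$ | $\phi_{8,p}$ |
| last term | $x/p$ | $p^{12}$ | $\phi_{12,p}$ |

The new weights in the first five rows arise as follows.

1. The image lattice consists of those $y$ whose second form contains the line $U_1=0$ modulo $p$.
2. The second form of $y$ has rank two modulo $p$, has vertex $(0:0:1)\notin\mathrm{Bs}(y)$, and vanishes there modulo $p^2$. Each member counted by $\varpi$ has exactly one lift modulo $p^2$ with this last property.
3. The common line becomes the base point $(0:0:1)$ of $y$. Pairs $(t,v)$ with $v\in\mathfrak l$ and $x_t\in\mathfrak m_v^2$ become lines in $y_t$ through that point.
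4. The second form of $y$ is nonsingular, and $\sum n'(v)=z(y)$.
5. The point $v$ becomes the line $U_1=0$, and $N(v)$ becomes the number of base points of $y$ on it. We sum over all lines.

Doing this successively at all primes outside $\mathcal P$ proves the proposition. Only finitely many primes matter. ∎

### Sizes of the weights

Put $\mathfrak c_p(x)=1$ if $\mathrm{Bs}(x)$ is finite, $\mathfrak c_p(x)=p^3$ if $p\mid x$, and $\mathfrak c_p(x)=p$ otherwise. Put $\mathfrak b_p=\gcd(p,\Delta)\,\mathfrak c_p$ and $\mathfrak c=\prod_{p\ge5}\mathfrak c_p$. A nonzero conic contains at most two lines and $O(p)$ points, so
$$\phi_{2,p},\ \phi_{4,p},\ p^{-1}\phi_{6,p},\ p^{-3}\phi_{8,p},\ p^{-3}\phi_{12,p}\ \ll\ \mathfrak b_p.\tag{6}$$
The locus where $\mathrm{Bs}(x)$ is infinite has density $O(p^{-4})$. Thus $\mathfrak b_p$ has mean $O(1)$ and mean square $O(p)$ on $V(\mathbb F_p)$.

We also have $\mathfrak c_p\le1+pN+p\,\#\{t:x_t=0\}+p^31_{p\mid x}$. By (4), for $s>1$,
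$$\sum{}'\frac{\mathfrak c(x)}{|\Delta(x)|^s}\le\prod_p\big(1+O(p^{3-4s})\big)\sum{}'\frac1{|\Delta(x)|^s}<\infty.\tag{7}$$

Split the tuples $\mathbf q$ into *blocks* $Q_j\le q_j<2Q_j$, with each $Q_j$ a power of two. For a block put
$$Q=Q_2,\qquad m=Q_4Q_6Q_8Q_{12},\qquad S=Q_6Q_8^3Q_{12}^3,\qquad P=\prod Q_j^{\,j},$$
$$D=\frac P{QmS}=Q\,Q_4^3Q_6^4Q_8^4Q_{12}^8.$$
Only $O(\log^5X)$ blocks have $P\ll X$. Since $\sum_{q<2Q}\gcd(q,n)\ll Q|n|^\epsilon$ for $n\neq0$, (6) and (7) give
$$\sum_{\mathbf q\text{ in the block}}\ \sum_{|\Delta(x)|\ll X/P}{}'\,|\Phi_{\mathbf q}(x)|\ll X^{1+\epsilon}/D.\tag{8}$$

## 4. The third derivative of $F$

**Proposition 4.** *At every point of $V^\circ(\mathbb R)$, and for every $h\ne0$, the Hessian of $\partial_hF$ has rank at least $5$.*

*Proof.* The notation in this proof is local. Since $V^\circ(\mathbb C)$ is one orbit, it suffices to work over $\mathbb C$ at one point, with $F$ a branch of $\Delta^{1/12}$ normalized to equal $1$ there. We must show that the cubic Taylor term $F_3$ has Hessian of rank at least $5$ at every nonzero point.

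**The cubic form.** Let $\zeta=e(1/3)$ and $i\in\mathbb Z/3$. View the pencil as a symmetric matrix of linear forms in $t=(t_1,t_2)^T$. Write its diagonal entries $m_i$, and the opposite off-diagonal entries $n_i$, as
$$m_i=\big((\zeta^i,\zeta^{-i})g+(e_1,e_2)\big)t,\qquad n_i=(\zeta^ip_i,\zeta^{-i}q_i)\,t,\qquad g=\begin{pmatrix}1+s+z&v_1\\v_2&1+s-z\end{pmatrix}.$$
These are twelve affine coordinates, centred at a point with determinant $t_1^3+t_2^3$. Put
$$\kappa_i=e_1\zeta^{-i}+e_2\zeta^i,\qquad\nu_i=v_1\zeta^{-i}+v_2\zeta^i,\qquad\mu_i=\nu_i-2\kappa_i.$$

First take $g=1$, and let $O_j$ denote terms of order at least $j$. The determinant $\prod m_i-\sum m_in_i^2+2\prod n_i$ has coefficients $a,b,c,d$, where
$$a=1+e_1^3-\sum(1+e_1\zeta^{-i})p_i^2+2\prod p_i,\qquad b=-3e_1-\sum\zeta^i(p_i^2+2p_iq_i)+O_3.$$
The coefficients $d,c$ arise by exchanging $(e_1,p,\zeta)$ with $(e_2,q,\zeta^{-1})$. The formula for the discriminant gives
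$$\begin{aligned}6(F-1)&=(a-1)+(d-1)-\tfrac13bc+\tfrac2{27}(b^3+c^3)+O_4\\&=-3e_1e_2-\sum(p_i^2+q_i^2)-e_1^3-e_2^3-\sum\kappa_i(p_i+q_i)^2+2\prod p_i+2\prod q_i+O_4.\end{aligned}$$
In general $F(g,e,n)=(\det g)^{1/2}F(1,eg^{-1},ng^{-1})$. Expanding, with $x_i=p_i+q_i$ and $y_i=p_i-q_i$, we obtain
$$\begin{aligned}12F_3={}&6\big[s(z^2+v_1v_2+e_1e_2)+e_1^2v_1+e_2^2v_2-\tfrac13(e_1^3+e_2^3)\big]\\&+\sum_i(x_i,y_i)D_i(x_i,y_i)^T+x_0x_1x_2+\sum_ix_iy_{i+1}y_{i+2},\end{aligned}$$
where
$$D_i=\begin{pmatrix}s+\mu_i&2z\\2z&s-\nu_i\end{pmatrix}.$$
This form is invariant under cyclic shifts of $i$, after rescaling $e,v$ by cube roots of unity.

**The Hessian.** Call $s,z,v_1,v_2,e_1,e_2$ the *diagonal* variables. Their block of the Hessian is $6\mathsf M$, where
$$\mathsf M=\begin{pmatrix}0&2z&v_2&v_1&e_2&e_1\\2z&2s&0&0&0&0\\v_2&0&0&s&2e_1&0\\v_1&0&s&0&0&2e_2\\e_2&0&2e_1&0&2(v_1-e_1)&s\\e_1&0&0&2e_2&s&2(v_2-e_2)\end{pmatrix}.$$
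The block of the pair $(x_i,y_i)$ is $2D_i$. The block between the other two pairs is $J_i=\begin{pmatrix}x_i&y_i\\y_i&x_i\end{pmatrix}$.

Let $r_0=\operatorname{rank}\mathsf M$, and let $r_1$ be the rank of the six diagonal rows of the Hessian. By symmetry, the Hessian has rank at least $2r_1-r_0$. We need two facts about $r_0$.

(a) *If $s\ne0$, then $r_0\ge3$, and equality forces $v=e$, $4e_1e_2=s^2$ and $4z^2=-s^2$.* This follows by taking the Schur complement of the $(z,v_1,v_2)$ block.

(b) *If $s=0$ and $(v,e)\ne0$, then $r_0\ge3$. If also $e_1e_2\ne0$, then $r_0\ge4$.* If $e_1e_2\neq0$, use the $(v,e)$ block. If $e_1\ne0=e_2$, use rows $s,v_1,e_1$ and columns $e_2,e_1,v_1$. If $e=0$ and $v_1\ne0$, use the $(s,v_2,e_1)$ block. The other cases are symmetric.

A variation of the diagonal variables is the same as a triple $(\dot D_i)$ of symmetric matrices with a common off-diagonal entry and with $\sum(\dot D_i)_{11}=\sum(\dot D_i)_{22}$. The *mixed block* of the Hessian kills this variation exactly when $\dot D_i(x_i,y_i)^T=0$ for all $i$. For a nonzero pair this means
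$$\dot D_i=k_i\begin{pmatrix}y_i^2&-x_iy_i\\-x_iy_i&x_i^2\end{pmatrix}\quad\text{for some }k_i.\tag{9}$$
We now distinguish cases by the number of nonzero pairs $(x_i,y_i)$.

**No nonzero pair.** The rank is $r_0+\sum\operatorname{rank}D_i$. If only $z$ is nonzero, it is $8$. Otherwise $r_0\ge3$, and we claim $\sum\operatorname{rank}D_i\ge2$. This is clear if $z\ne0$. If $z=0$, it holds because the $D_i$ are not all zero and sum to the scalar $3s$.

**One nonzero pair**, say that of index $0$. The Hessian is the direct sum of an $8\times8$ block and $\begin{pmatrix}2D_1&J_0\\J_0&2D_2\end{pmatrix}$. The first block has rank at least $3$. This follows from (a) and (b) unless $s=v=e=0$. In that case either $r_0=0$ and $r_1\ge2$, or $r_0=2$ and $r_1\ge3$.

We are therefore done unless the second block has rank one. Then $x_0=\pm y_0$, and $D_1,D_2$ are nonzero multiples of $J_0$. So $s+\mu_j=s-\nu_j=\pm2z\ne0$ for $j=1,2$, with a common sign. Hence $v_1=v_2=e_1=e_2$ and $(s+e_1)^2=4z^2\ne0$. By (a) and (b), $r_0\ge4$, which suffices.

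**Two nonzero pairs**, say those of index $1,2$. By (9), the mixed block has rank $4$, unless $x_1y_1=x_2y_2=0$, when it has rank $3$. The rows $x_0,y_0$ vanish in the diagonal columns and contain $J_1$. They add at least $1$ to the rank, and they add $2$ when $x_1y_1=0$.

**Three nonzero pairs.** The kernel of the mixed block is defined by the conditions that $k_ix_iy_i$ is independent of $i$ and $\sum k_i(x_i^2-y_i^2)=0$. It has dimension at most one unless all $x_iy_i=0$.

So assume that each pair has one nonzero coordinate $c_i$ and one *idle* coordinate equal to zero. The mixed block then has rank $4$. Suppose that the Hessian also has rank $4$. Then $r_0=4$, and every vector killed by the mixed block, from either side, is killed by the Hessian.

We may assume that pairs $1$ and $2$ have idle coordinates of the same kind.

* If $x_1,x_2$ are idle, the variation $\dot e=(1,-1)$, $\dot v=\dot s=\dot z=0$ is killed. Applying $\mathsf M$ gives $e=0$ and $v_1=v_2=s/2$.
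* If $y_1,y_2$ are idle, the variation $\dot e=(1,-1)$, $\dot v=2\dot e$, $\dot s=\dot z=0$ is killed. Applying $\mathsf M$ gives $e_1=e_2=s$ and $v_1=v_2=-s/2$.

The idle columns of the mixed block have the single nonzero entry $4c_i$, in row $z$. So the $3\times3$ idle block kills the plane orthogonal to $(c_i)$, and equals $(\lambda c_ic_j)$ for some $\lambda$. By inspection, its off-diagonal entries are either all $0$ or all of the form $c_k$, where $\{i,j,k\}=\{0,1,2\}$. Thus $\lambda=0$, or $\lambda^2c_i^2=1$ for all $i$. In either case its diagonal entries are equal.

These entries are $s$ for the indices $1,2$, and one of $0,4s,-8s$ for the index $0$. So $s=0$, whence $v=e=0$ and $r_0\le2$. This is a contradiction. ∎

## 5. Two exponential sum estimates

Let $\mathfrak a(y)=u(y)e(\pm c_0TF(y))$, where $u$ ranges over a bounded set of smooth functions supported in a fixed compact subset of $V^\circ(\mathbb R)$. The functions $\mathfrak a(ky)$ with $k\in\mathcal K$ form a family of the same kind.

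**Lemma 5.** *There are $c>0$ and a compact $\Omega'\subset V^\circ(\mathbb R)$, depending only on the fixed support, with the following property. Suppose $X^{1/120}\ll\ell\ll T\ll X$ and $\alpha+\beta+\gamma\ll\log X$. Then for every translate $\mathcal C$ of $\ell^{-1}a^{-1}V(\mathbb Z)$,*
$$\sum_{y\in\mathcal C}\mathfrak a(y)\ll X^{-c}\,\#(\mathcal C\cap\Omega').$$

*Proof.* At each $y_0\in V^\circ(\mathbb R)$ there is a coordinate $i$ with $w_i\ge1$ and $\partial_iF(y_0)\ne0$. Otherwise $a^n\nabla F(y_0)\to0$, contradicting $\Delta(\nabla F(y_0))\ne0$.

Whenever $\partial_iF(y_0)\ne0$, the restriction of $\Delta$ to the line through $y_0$ in direction $i$ is nonconstant of degree at most $6$. So $F$ is not a polynomial on that line, and $\partial_i^kF(y_0)\ne0$ for some $k\ge121$.

By a finite partition of unity, independent of $a$, we may assume that $u$ is supported in a small cube on whose double $|\partial_i^kF|\asymp1$, where $w_i\ge1$. Each line of $\mathcal C$ in direction $i$ that meets the cube has $N\asymp\ell w_i$ points in the doubled cube.

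By [HB, Theorem 1], if $k\ge3$ and $|f^{(k)}|\asymp\lambda_k$ on $(0,N)$, then
$$\sum_{n\le N}e(f(n))\ll N^{1+\epsilon}\Big(\lambda_k^{1/k(k-1)}+N^{-1/k(k-1)}+(N^k\lambda_k)^{-2/k^2(k-1)}\Big).$$
Here $\lambda_k=TN^{-k}\ll N^{-1}$. By partial summation, each line contributes $O(NX^{-c})$. ∎

**Lemma 6.** *Let $L$ be large, and put $Z_*=\min(L^3/T,\,T/L)$ and $Y=Z_*\mu$. If $Y\ge1$, then for every translate $\mathcal C$ of $L^{-1}a^{-1}V(\mathbb Z)$,*
$$\sum_{y\in\mathcal C}\mathfrak a(y)\ll L^{12}Y^{-30/29}.$$

*Proof.* We have $Z_*\le L$ and $w_i\ge\mu$, so $Lw_i\ge1$ for all $i$. Put $H=Y^{5/29}$. Some cube of side $H/L$ contains at least $H^{12}$ lattice points. Use their differences from one of them as shifts in van der Corput's inequality. This gives
$$\Big|\sum_{\mathcal C}\mathfrak a\Big|^2\ll L^{24}H^{-12}+L^{12}\max_h\Big|\sum_{y\in\mathcal C}\mathfrak a(y+h)\overline{\mathfrak a(y)}\Big|,\tag{10}$$
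where $(Lw_{\max})^{-1}\le|h|\ll H/L$.

The phase in the last sum is $\pm c_0\nu\,(F(y+h)-F(y))/|h|$, with $\nu=T|h|$. The difference quotient equals $\partial_{h/|h|}F+O(|h|)$, with all derivatives. A symmetric matrix of rank $r$ has a nonzero principal minor of size $r$. So by Proposition 4 and compactness, after a finite partition of unity, the quotient has a uniformly nondegenerate Hessian in some set $J$ of $r\ge5$ coordinates.

Fix the other coordinates and apply Poisson summation in these. For $\nu\ge1$, each resulting integral is $O(\nu^{-r/2})$. The integrals decay rapidly outside a set of $O(\prod_{i\in J}(1+\nu/(Lw_i)))$ frequencies. So the last sum in (10) is
$$\ll L^{12}\prod_{i\in J}\Big(\frac{\nu^{1/2}}{Lw_i}+\nu^{-1/2}\Big)\ll L^{12}\Big(\frac H{Z_*}\Big)^{r/2}\prod_{i\in J}\max(w_i^{-1},w_{\max}^{1/2}).$$
For $\nu<1$ the first bound is trivial.

The logarithm of the maximum is at most $\alpha+4\beta+2\gamma$ for $a_{11}$ and $b_{11}$, and at most $\alpha+\beta+2\gamma$ for the other coordinates. The last product is therefore at most $\mu^{-r/2}$. So (10) is
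$$\ll L^{24}\big(H^{-12}+(H/Y)^{5/2}\big)\ll L^{24}Y^{-60/29}.\qquad∎$$

What matters below is that $30/29>1$.

## 6. The high-frequency estimate

Fix $W\in C_c^\infty(\frac12,2)$ with $0\le W\le1$ and $W=1$ near $1$. A *piece of frequency $T$* is a function
$$k(r)=W(r)\int b(\theta)e(\theta T(r-1))\,d\theta,$$
where $b$ lies in a fixed bounded set of smooth functions supported in $\frac12\le|\theta|\le2$. Put $R_{\mathbf q}=(X/P_{\mathbf q})^{1/12}$.

**Proposition 7.** *There is an absolute $\delta\in(0,10^{-4}]$ with the following property. For every $\epsilon>0$, every block, and every piece $k$ of frequency $T$ with $X^\epsilon\le T\ll X^{1/6+\delta}/D$,*
$$\sum_{\mathbf q\text{ in the block}}\Big|\sum{}''\Phi_{\mathbf q}(x)\,k(F(x)/R_{\mathbf q})\Big|\ll X^{5/6-\delta+\epsilon}.\tag{11}$$
*The same holds with $|\Phi_{\mathbf q}|$ in place of $\Phi_{\mathbf q}$.*

The proof treats both weights at once. The function $\phi_{2,p}$ has constant sign, and for the other factors we use only invariance, periodicity and (6).

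Write $q=q_2$, $m_{\mathbf q}=q_4q_6q_8q_{12}$ and $\mathfrak q=Mqm_{\mathbf q}$. Put
$$R=(X/P)^{1/12},\qquad L=T/R,\qquad\ell=LQ^{-1/2},\qquad\Lambda=Qm\ell,$$
$$Z=L^3/T=T^2/R^3,\qquad Z_1=Zm^{3/2}.$$
Since $P\le D^2$, we have $R\ge1$, and so $\ell\le L\le T\le X$.

### Step 1. The dual sum

Let $f(x)=\omega(x)k(F(x))$ on the chosen signature, and $f=0$ elsewhere. The Fourier transform $\hat f(T\xi)$ is an integral over $(x,\theta)$ with phase $T[\theta(F(x)-1)-\langle x,\xi\rangle]$.

The critical points satisfy $F(x)=1$ and $\xi=\iota(x/\theta)$. They are nondegenerate because $\iota$ is a diffeomorphism. The critical values are $-T\theta=\pm c_0TF(\xi)$. Stationary phase in $13$ variables gives
$$\hat f(T\xi)=T^{-13/2}\sum_\pm u_\pm(\xi)e(\pm c_0TF(\xi))+O_N\big(T^{-N}(1+|\xi|)^{-N}\big),\tag{12}$$
with $u_\pm$ as in §5.

By (1) and Poisson summation, the inner sum in (11) equals
$$R_{\mathbf q}^{12}\int_{G^1/\Gamma}\sum_\xi\hat\Phi_{\mathbf q}(\xi)\,\hat f(R_{\mathbf q}\,{}^tg^{-1}\xi/\mathfrak q)\,dg.$$
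Here $\hat\Phi_{\mathbf q}(\xi)=\mathfrak q^{-12}\sum_{x\bmod\mathfrak q}\Phi_{\mathbf q}(x)e(\langle x,\xi\rangle/\mathfrak q)$ on the dual lattice, and we extend it by zero to $V(\mathbb Z)$.

By Lemma 2, both the original integrand and the contribution of the main term of (12) vanish unless $g\Gamma$ has a representative with entries $X^{O(1)}$. So the error in (12) contributes negligibly. We unfold the main term by (1), obtaining a sum over nondegenerate orbits $\xi$.

Write $\hat\Phi_{\mathbf q}=\pm\Psi\prod_{p\mid q}\hat\phi_{2,p}$. The function $\Psi$ is invariant and has period $2Mm_{\mathbf q}$. By (6), Cauchy–Schwarz and Parseval,
$$\max|\Psi|\ll X^\epsilon S,\qquad\sum_{\xi\bmod2Mm_{\mathbf q}}|\Psi(\xi)|\ll X^\epsilon Sm^7.\tag{13}$$

The function $-\phi_{2,p}$ is the sum of the indicator functions of the conjugates of the subspace $a_{11}=a_{12}=a_{22}=0$. The annihilator of this subspace is given by $B=0$ and $a_{13}=a_{23}=a_{33}=0$. Apply (4) with $h\xi=(A,B/p)$. This divides $F$ by $p^{1/2}$ and replaces $-\hat\phi_{2,p}$ by $p^{-3}\rho_p$, where
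$$\rho_p(\xi)=\#\{(t,v):v\text{ lies in the kernel of }\xi_t\bmod p\}.$$

Put $\rho_q=\prod_{p\mid q}\rho_p$ and fold back using $\omega$. Up to a negligible error, the left side of (11) is bounded by two expressions of the form
$$R^{12}T^{-13/2}Q^{-3}\sum_{\mathbf q}\int_{G^1/\Gamma}|\mathcal S_{\mathbf q}(g)|\,dg,\qquad\mathcal S_{\mathbf q}(g)=\sum_{\xi\in V(\mathbb Z)}\rho_q(\xi)\Psi(\xi)\,\mathfrak a(g\xi/\Lambda_{\mathbf q}).\tag{14}$$
Here $\Lambda_{\mathbf q}=Mq^{1/2}m_{\mathbf q}T/R_{\mathbf q}\asymp\Lambda$, and $\mathfrak a$ is as in §5. Its support lies in a compact set independent of $\Sigma$ and $\delta$. So the constant $c$ of Lemma 5 is absolute. We take $\delta=\min(10^{-4},c/300)$.

A pencil with no zero member has at most two members of rank one. Hence
$$\rho_p(\xi)\ll\gcd(p,\Delta(\xi))+p^2\,\#\{t:\xi_t\equiv0\}\ll\mathfrak b_p(\xi).\tag{15}$$

### Step 2. The bound without cancellation

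By (1), (7), (13) and (15), the sum over $\mathbf q$ in (14) is $\ll X^\epsilon QmS\Lambda^{12}$. So (14) is $\ll X^\epsilon\mathcal B$, where $\mathcal B=Q^4Sm^{13}T^{11/2}$.

We have $T^2=ZX^{1/4}P^{-1/4}$. Comparing exponents of each $Q_j$ gives $Q^4Sm^{13}\le D^{7/2}P^{1/4}m^{3/2}$. The hypothesis on $T$ therefore gives
$$\mathcal B\ll X^{5/6+7\delta/2}Z_1.\tag{16}$$
It also gives
$$R/L=L/Z=R^2/T\gg X^{-\delta}DP^{-1/6}\ge X^{-\delta}Q^{2/3}m^{7/3}.$$
Consequently, with $Z_*=\min(Z,R)$ as in Lemma 6,
$$Z_*\gg X^{-2\delta}Z,\qquad\ell\gg X^{-\delta}Z_1(Qm^5)^{1/6}.\tag{17}$$

If $\mathcal B\le X^{5/6-\delta}$ we are done, so assume otherwise. Then $Z_1\gg X^{-5\delta}$ by (16). Put $y=X^{6\delta}\ell$. By (17), $Qm^5\ll y^6$, and $T=\ell^3(Qm)^{3/2}/Z_1\ll y^{12}$. Hence $\mathcal B\ll y^{90}$, and so $\ell\ge X^{1/120}$ for large $X$.

We shall prove that
$$\sum_{\mathbf q}\int|\mathcal S_{\mathbf q}(g)|\,dg\ll X^{5\delta-c/30+\epsilon}\,QmS\Lambda^{12}/Z_1.\tag{18}$$
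By (16), this bounds (14) by $X^{5/6+9\delta-c/30+\epsilon}$, which proves the proposition.

The weight $\rho_q\Psi$ has period $2\mathfrak q$, and $\Lambda_{\mathbf q}/(2\mathfrak q)\asymp\ell$. So Lemma 5 applies to each residue class modulo $2\mathfrak q$. We split the fundamental domain according to the size of $\mu$.

### Step 3. The region $\mu\ge1/\ell$

Write $\rho_q=\sum_{t\in\mathbb P^1(\mathbb Z/q)}\rho_{q,t}$, where $\rho_{q,t}(\xi)$ counts the kernel points of $\xi_t$. The function $\rho_{q,t}$ is periodic under the lattice
$$V_t=\{\xi:\xi_t\equiv0\bmod q\}=q^{1/2}g_tV(\mathbb Z).$$
Here the $g_t\in\mathrm{SL}_2(\mathbb R)$ are the normalized representatives for the $q$-th Hecke operator. The sum of $\rho_{q,t}$ over $V(\mathbb Z)/V_t$ is $\prod_{p\mid q}p^3(p^2+p+1)\ll q^{5+\epsilon}$.

For $g\in G^1/\Gamma$, let $\mathfrak B(g)$ be the supremum of $L^{-12}|\sum_{\mathcal C}\mathfrak a|$ over all translates $\mathcal C$ of $(2R_{\mathbf q}/T)\,gV(\mathbb Z)$. Splitting into cosets of $2Mm_{\mathbf q}V_t$ and using (13), we get
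$$|\mathcal S_{\mathbf q}(g)|\ll X^\epsilon Q^5Sm^7L^{12}\sum_t\mathfrak B(gg_t).$$

Each such coset consists of $q^6$ classes modulo $2\mathfrak q$. In the present region all $\ell w_i\ge1$, so by Lemma 5 each class contributes $O(X^{-c}\ell^{12})$. Thus $\mathfrak B(gg_t)\ll X^{-c}$.

We may therefore replace $\mathfrak B$ by $\min(\mathfrak B,X^{-c})$ and then integrate over all of $G^1/\Gamma$. The Hecke correspondence preserves Haar measure, so the sum over $t$ only multiplies the integral by $O(q^{1+\epsilon})$.

Lemma 6 and the inequality $\min(x,y)\le x^{29/30}y^{1/30}$ give
$$\min(\mathfrak B(ka^{-1}),X^{-c})\ll X^{-c/30}\min\big(1,(Z_*\mu)^{-1}\big).$$
By (2), the integral of this is $\ll X^{-c/30+\epsilon}/Z_*$. So for each $\mathbf q$ the region contributes
$$\ll X^{-c/30+\epsilon}S\Lambda^{12}m^{-5}/Z_*.$$
By (17), this is acceptable for (18).

### Step 4. The region $\mu<1/\ell$

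Choose a compact $\Omega\subset V^\circ(\mathbb R)$ such that $\Lambda a\Omega$ contains all $\xi$ counted in $\mathcal S_{\mathbf q}(ka^{-1})$ or on the right side of Lemma 5. We may assume that Lemma 2 applies, since otherwise the sum is empty.

*A weighted count.* We first show that
$$\sum_{q<2Q}\ \sum_{\xi\in V(\mathbb Z)\cap\Lambda a\Omega}\rho_q(\xi)\ll X^\epsilon Q\prod_i(1+\Lambda w_i).\tag{19}$$
By (15), with $d$ squarefree,
$$\sum_{q<2Q}\rho_q(\xi)\ll X^\epsilon Q\sum_{d<2Q}d\cdot\#\{t\in\mathbb P^1(\mathbb Z/d):\xi_t\equiv0\bmod d\}.$$
Write $d=d_1d_2$, where $d_2$ collects the primes at which $t$ selects the member $A$. For given $d_1,d_2$ there are $d_1$ choices of $t$.

Given $t$ and $A$, the form $B$ is determined modulo $d_1$. Three coordinates of $B$ have $\Lambda w_i\ge\Lambda\gg d_1$, namely $b_{33}$, $b_{23}$, and one of $b_{13},b_{22}$. This saves a factor $d_1^3$.

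Also $d_2\mid A$, and by (3) some coefficient of $A$ other than $a_{33}$ is nonzero. So $d_2\ll\Lambda w(a_{23})\le\Lambda w(a_{33})$, which saves a factor $d_2^2$. Since $\sum d_1d_2\cdot d_1\cdot d_1^{-3}d_2^{-2}\ll X^\epsilon$, (19) follows.

Lemmas 2 and 5, together with (13) and (19), now give
$$\mu\sum_{\mathbf q}|\mathcal S_{\mathbf q}(ka^{-1})|\ll X^{-c+\epsilon}QmS\Lambda^{12}e^{E_I}.\tag{20}$$

*Where the sum is negligible.* Put $e^\tau=CT/\ell$, with $C$ a large constant. Suppose that at every point of $\Omega$ whose $I$-coordinates vanish, there is an $i$ with $w_i>e^\tau$ and $\partial_iF\ne0$. Then $\mathcal S_{\mathbf q}$ is negligible. To see this, use a partition of unity and apply Poisson summation in the coordinate $i$ on each class modulo $2\mathfrak q$. The nonzero frequencies have size $\gg\ell w_i>CT$, so no frequency has a stationary point.

Hence, unless the sum is negligible,
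$$\alpha-\beta-2\gamma\le\tau,\qquad-\alpha+2\beta+\gamma\le\tau,\tag{21}$$
$$\alpha+2\beta+4\gamma\le\tau\quad\text{if }a_{22}\in I.\tag{22}$$

The left sides of (21) are $\log w(b_{12})$ and $\log w(a_{23})$. The gradient $\nabla F$ lies in $V^\circ$. By (3) and symmetry, it cannot vanish in all of $b_{12},b_{13},b_{22},b_{23},b_{33}$, nor in all of $a_{23},a_{33},b_{23},b_{33}$. This gives (21).

For (22), we check that $\partial\Delta/\partial b_{33}\ne0$ whenever $U_3\mid A$ and $\Delta\ne0$. A substitution fixing $U_3$ reduces this to the case $A=U_2U_3$. There $\Delta$ is a constant multiple of
$$b_{11}^2(b_{12}^2-4b_{11}b_{22})(b_{13}^2-4b_{11}b_{33}),$$
and the assertion is clear.

*The nine rows.* Put $\vartheta=\tau-2\lambda$. Then
$$e^\vartheta\asymp(ZQ^{1/2}m^2)^{-1}\le Z_1^{-1}\ll X^{5\delta}.$$
We bound $E_I$ in each row of Lemma 2, up to $O(1)$.

* In rows 1–3, $e^{E_I}\ll1/\ell\ll X^\delta/Z_1$ by (17).
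* In row 4, $E_I\le\vartheta$ by (21).
* In row 5, $-\alpha+3\beta\le\frac43(-\alpha+2\beta+\gamma)+\frac13(\alpha+\beta-\gamma)$. Since $a_{13}\notin I$, (21) gives $E_I\le\frac43\vartheta$.
* In row 6, $\alpha-3\gamma\le\frac43(\alpha-\beta-2\gamma)+\frac13(-\alpha+4\beta+2\gamma)$. Since $b_{11}\notin I$, (21) gives $E_I\le\frac43\vartheta$.
* In rows 7, 8 and 9, (22) bounds $E_I$ by $\vartheta$, $2\vartheta$ and $\vartheta$ respectively.

In every case $e^{E_I}\ll X^{5\delta}/Z_1$. Insert this in (20) and integrate over $\alpha,\beta,\gamma\ll\log X$. This proves (18) and Proposition 7. ∎

## 7. Proof of Theorem 1

**Lemma 8.** *Consider the étale quartic algebras that satisfy $\Sigma$ and are not $S_4$-fields, weighted by $1/|\operatorname{Aut}K|$. The number with $|\operatorname{Disc}K|\le X$ is a linear combination of $X\log X$, $X$ and $X^{5/6}$, plus $O(X^{4/5})$.*

*Proof.* We sort by the image of Galois in $S_4$. There are $O(X^{0.78})$ fields with group $A_4$, by [BS+, Theorem 1.4].

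The images $S_3$ and $C_3$ give products of $\mathbb Q$ with a cubic field. By [BTT, Theorem 1.3], cubic fields with finitely many local conditions number $c_1X+c_2X^{5/6}+O(X^{2/3+\epsilon})$. Only $O(X^{1/2})$ of them have nontrivial automorphisms.

The remaining images are $2$-groups. Such a $K$ is a quadratic étale extension of a quadratic étale algebra $k$. This structure is unique unless $K$ is $\mathbb Q^4$, $k\times k$ or a biquadratic field, and these exceptions number $O(X^{1/2+\epsilon})$. So we may count pairs $(k,K/k)$, as in [CDO].

Let $k$ be a field of degree at most two and discriminant $d$. Consider the conductor Dirichlet series of the idèle class characters of $k$ of order dividing $2$, with prescribed components above $\mathcal P$. By Poisson summation on the idèles modulo squares (cf. [Wr]), it equals
$$\sum_\chi c_\chi(s)\,L^{\mathcal P}(s,\chi)/\zeta_k^{\mathcal P}(2s).$$
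Here $\chi$ runs over the characters of order dividing $2$ that are unramified outside $\mathcal P$. The $c_\chi$ are Dirichlet polynomials, uniformly bounded for $\Re s\ge\frac12$. By genus theory there are $O(|d|^\epsilon)$ terms.

Apply Perron's formula at height $Y^{1/3}$ with the convexity bound. The number of extensions with conductor norm at most $Y$ is $c_kY+O(Y^{2/3+\epsilon}|d|^{1/4+\epsilon})$, where $c_k\ll|d|^\epsilon$. Summing over quadratic fields with $Y=X/d^2$ gives a multiple of $X$ plus $O(X^{2/3+\epsilon})$.

For $k=\mathbb Q^2$, we have finitely many products of two such series over $\mathbb Q$. The same argument gives the same error, with a possible term $X\log X$. ∎

### Removing the smoothing

Let $\Theta$ be the indicator function of $(-\infty,1]$. Fix a real even Schwartz function $\kappa$ whose Fourier transform equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Let $\Theta_T$ be the convolution of $\Theta$ with $T\kappa(T\,\cdot)$. Then
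$$(\Theta-\Theta_T)(r)\ll_N(1+T|r-1|)^{-N}.$$
Moreover, $W(\Theta_T-\Theta_{T/2})$ is a piece of frequency $T$, with $b(\theta)=(\hat\kappa(2\theta)-\hat\kappa(\theta))/(2\pi i\theta)$.

Let $\epsilon>0$ be small. Put $T_0=X^\epsilon$, $\ \mathcal E=W\cdot(\Theta-\Theta_{T_0})$ and $r_K=(|\operatorname{Disc}K|/X)^{1/12}$. We claim that
$$\sum_K\frac{\mathcal E(r_K)}{|\operatorname{Aut}K|}\ll X^{5/6-\delta+5\epsilon},\tag{23}$$
where $K$ runs over all étale quartic algebras satisfying $\Sigma$.

Apply Proposition 3 and consider one block. If $D>X^{1/6+\delta-3\epsilon}$, then (8) suffices. Otherwise choose $T_1=2^jT_0\asymp X^{1/6+\delta}/D$. As in [BTT], the smoothing scale depends on the density of the block. The function $W(\Theta_{T_1}-\Theta_{T_0})$ is a sum of $O(\log X)$ pieces covered by Proposition 7.

For the remainder, put $T'=T_1X^{-\epsilon}$. Fix a function $J\ge0$ with $J\ge1$ on $[-1,1]$ and $\hat J\in C_c^\infty$. Up to a negligible error,
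$$W(r)\,|\Theta-\Theta_{T_1}|(r)\ll W(r)J(T'(r-1)).$$
We sum this majorant against $|\Phi_{\mathbf q}|$, and decompose the Fourier transform of $J(T'(r-1))$ dyadically using $\hat\kappa$.

The part with frequencies $O(T_0)$ is pointwise $O(T_0/T')$. By (8), it contributes $O(X^{5/6-\delta+3\epsilon})$. Each other part is $T/T'$ times a piece of frequency $T$, with $T_0\le T\ll T'$ and
$$b(\theta)=\hat J(\theta T/T')\,(\hat\kappa(\theta)-\hat\kappa(2\theta)).$$
Proposition 7 covers these. This proves (23).

The function $\mathcal E$ has bounded total variation. Its integral against any fixed smooth function is negligible, because the Fourier transform of $\Theta-\Theta_{T_0}$ vanishes on $[-T_0,T_0]$. By partial summation and Lemma 8, the algebras that are not $S_4$-fields contribute $O(X^{4/5})$ to (23). Since $S_4$-quartic fields have no nontrivial automorphisms,
$$\sum_{K\in\mathcal F(\Sigma)}(W\Theta)(r_K)=\sum_{K\in\mathcal F(\Sigma)}(W\Theta_{T_0})(r_K)+O(X^{5/6-\delta+5\epsilon}).\tag{24}$$

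### The main terms

This is the only place where Theorem A is used. For $X\ge1$, divide its error term by $X^{0.82}$. We obtain a pointwise bounded family of continuous linear functionals on the Fréchet space of smooth $\psi$ supported in $[2^{-12},2^{12}]$. By the Banach–Steinhaus theorem, the error is $O(\|\psi\|_{C^n}X^{0.82})$ for some $n=n(\Sigma)$.

Apply this to $\psi(y)=(W\Theta_{T_0})(y^{1/12})$, whose $C^n$ norm is $O(X^{n\epsilon})$. Choose $\epsilon$ with $n\epsilon\le0.01$ and $5\epsilon\le\delta/2$. Replacing $\Theta_{T_0}$ by $\Theta$ changes $\tilde\psi(1)$ and $\tilde\psi(5/6)$ negligibly. So by (24), the formula of Theorem A holds for the discontinuous weight $(W\Theta)(y^{1/12})$, with error $O(X^{5/6-\delta/2})$.

Finally, the function
$$1_{(1/2,1]}(r)-(W\Theta)(r)+(W\Theta)(2r)$$
lies in $C_c^\infty(0,\infty)$. Hence the same formula holds for the sharp range $2^{-12}X<|\operatorname{Disc}K|\le X$. Summing over such ranges proves Theorem 1, with $\delta_0=\delta/2$. ∎
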